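\documentclass[12pt, reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem}
\usepackage[OT2,T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thmI}{Theorem I}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\frakH}{{\mathfrak H}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calV}{{\mathcal V}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
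\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\HH}{H}
\newcommand{\defi}[1]{\textsf{#1}}

\title{On zero-cycles on double covers of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14G12, 14F22, 14C25}

\begin{document}

\begin{abstract}
Let $X$ be a double cover of $\PP^2_\Q$ branched along a smooth curve with a rational point. We prove the $2$-primary part of Colliot-Th\'el\`ene's local-global conjecture for zero-cycles for almost all quadratic twists of $X$, assuming the generalized Riemann hypothesis and the finiteness of the $2$-primary Tate--Shafarevich groups of hyperelliptic Jacobians. The obstruction is given exactly by an explicit group of Brauer classes attached to $2$-torsion points on the Jacobian of the branch curve. The result applies to K3 surfaces of Picard number one and to surfaces of general type, and the obstruction can be transcendental.
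\end{abstract}
\maketitle

\section{Introduction}

\subsection{Outline of the main results}
Let $X$ be a smooth, projective, geometrically integral variety over $\Q$, and let $(z_v)_v$ be zero-cycles of a common degree on the varieties $X_{\Q_v}$. If they come from a global zero-cycle, then $\sum_v\inv_v\alpha(z_v)=0$ for all $\alpha\in\Br X$. Colliot-Th\'el\`ene~\cite{CT95}, extending conjectures made with Sansuc and by Kato and Saito, predicted a converse. If these relations hold, then for each integer $k\ge1$ there should be a global zero-cycle having the same \'etale cohomology class modulo $k$ as $z_v$ at every finite place $v$.

We study this conjecture for double planes. Let $F\in\Z[x_0,x_1,x_2]$ be a form of degree $2e\ge4$ defining a smooth curve $B$ over $\Q$, and let
\[
X^d\colon\ dz^2=F(x_0,x_1,x_2).
\]
This is a K3 surface when $e=3$ and a surface of general type when $e\ge4$. Creutz and Viray~\cite[\S5]{CV15} described the $2$-torsion of its geometric Brauer group in terms of $B$. In \S\ref{sec:notation} we define a subgroup $\frakH_0$ of the rational $2$-torsion of the Jacobian of $B$, and in \S\ref{sec:residues} we attach to each $\chi\in\frakH_0$ a class $\beta_\chi\in\Br X^d[2]$. Our result is that, for almost every $d$, these classes are the only obstruction at the prime $2$.

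\begin{thmI}
Suppose that $B(\Q)\ne\emptyset$. Assume the generalized Riemann hypothesis for Dedekind zeta functions, and assume that $\Sha(J)[2^\infty]$ is finite for every Jacobian $J$ of a hyperelliptic curve over $\Q$. Then all but $o(x)$ of the squarefree integers $d$ with $|d|\le x$ have the following property.

Let $(z_v)_v$ be zero-cycles of a common degree on the surfaces $X^d_{\Q_v}$, and suppose that
\[
\sum_v\inv_v\beta_\chi(z_v)=0\qquad\text{for all }\chi\in\frakH_0 .
\]
Then for every $k\ge1$ there is a zero-cycle $z$ of that degree on $X^d$ such that $\alpha(z)=\alpha(z_v)$ for all places $v$ and all $\alpha\in\Br X^d_{\Q_v}[2^k]$. In particular, $z$ and $z_v$ have the same class in $\HH^4(X^d_{\Q_v},\mu_{2^k}^{\otimes2})$ for every finite $v$.
\end{thmI}
\noindent(See Theorem~\ref{thm:relations} for the dual statement.)

No condition is imposed on the degree of $F$, on the Picard number, on the Galois action on cohomology, or on the bad reduction. As an application, the $2$-rank of the Chow group of zero-cycles of $X^d$ is at least a constant multiple of $\log\log|d|$ for almost all $d$ (Corollary~\ref{cor:rank}).

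The theorem falls short of the full conjecture. It is conditional, it says nothing about odd primes, and it does not decide the conjecture for any one prescribed surface. Since $B(\Q)\subseteq X^d(\Q)$, its content is weak approximation rather than the Hasse principle.

\subsection{Discussion}
Most known cases of the conjecture come from fibrations with rationally connected fibers, following Salberger~\cite{Sal88} and Harpaz and Wittenberg~\cite{HW16}. For K3 surfaces, Ieronymou~\cite{Ier21} deduced it from Skorobogatov's conjecture on rational points, and Gazaki and Love~\cite{GL24} gave evidence for certain Kummer surfaces. Assuming finiteness of Tate--Shafarevich groups, Colliot-Th\'el\`ene, Scavia and Skorobogatov~\cite{CTSS26} constructed zero-cycles of degree one on suitably general, locally soluble surfaces $z^2=f_1(x_1)f_2(x_2)$. Under the same assumption, \cite{BGN26} describes zero-cycles on Kummer varieties by an obstruction that is a priori finer than that of Brauer and Manin. The last three works use a covering of the variety by an abelian variety or a product of curves. We have no such covering at our disposal.

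Instead we use the hyperelliptic curves on $X^d$ that lie over rational curves in the plane. If the $2$-Selmer group of such a curve has dimension one, then finiteness of $\Sha$ yields a divisor class, and hence a zero-cycle. This device goes back to Swinnerton-Dyer~\cite{SD95}; see also~\cite{HS16}. We vary Selmer groups one prime at a time, as in~\cite{MR10,Yu16}. The view of this as a Markov process is taken from~\cite{KMR14}, and the use of boxes of primes from~\cite{Smi22}.

The difficulty is that the local obstruction groups of $X^d$ grow with the number of prime factors of $d$, while each curve supplies only one cycle. No fixed finite set of curves is therefore enough. We work with about $(\log\log x)^3$ curves at once, chosen so that their Galois representations are independent and their initial Selmer ranks are small. A linear relation among local cycles that does not come from the Brauer group then survives all of these curves with exponentially small probability, and we can sum over all such relations.

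\subsection{Outline}
In \S\ref{sec:notation} we fix notation and collect the facts about Selmer groups that we need. The evaluation of Brauer classes at primes dividing $d$ is computed in \S\ref{sec:residues}. We construct the curves in \S\ref{sec:curves}, follow their Selmer groups under a random twist in \S\ref{sec:random}, and prove Theorem~I in \S\ref{sec:main}. An example with a transcendental obstruction is given in \S\ref{sec:example}.

\section{Notation and Background}\label{sec:notation}

\subsection{General notation}
We write $G_k$ for the absolute Galois group of a field $k$, and $A\{2\}$ for the $2$-primary torsion of an abelian group $A$. We identify $\F_2$ with $\frac12\Z/\Z$. For a smooth projective variety $Y$, we let $A_0(Y)$ denote the Chow group of zero-cycles of degree zero. We refer to~\cite{CTS21} for residues and purity.

The generalized Riemann hypothesis is used only through the following form of the Chebotarev theorem~\cite[Th\'eor\`eme 4, Proposition 6]{Ser81}. Let $E/\Q$ be Galois of degree $D$, let $P$ be the product of the ramified primes, and let $\mathcal C$ be a conjugacy class. Then
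\begin{equation}\label{eq:GRH}
\#\{Y<p\le2Y:\Frob_p\in\mathcal C\}=\frac{\#\mathcal C}{D}\int_Y^{2Y}\frac{dt}{\log t}+O\big(\#\mathcal C\cdot Y^{1/2}\log(YDP)\big).
\end{equation}
Whenever we choose a prime at random, we also choose a place of $\Qbar$ above it according to the invariant measure. Frobenius is then an element, rather than a conjugacy class, in every finite Galois extension in which the prime is unramified.

\subsection{Double planes}
Fix $F$ and a point $b_0\in B(\Q)$. All constants below may depend on these, but not on $d$ or $x$. Let $J_B$ be the Jacobian of $B$, and let $g$ be its dimension. We regard $B$ as the curve $z=0$ on each $X^d$.

For a place $v$ and $c\in\Q_v^\times$, let $\Lambda_v(c)$ be the image of the evaluation map
\[
\Br(X^c_{\Q_v})\{2\}\longrightarrow\Hom\big(A_0(X^c_{\Q_v}),\Q/\Z\big).
\]
The group on the left has finite $2$-torsion, so it is of cofinite type, and hence $\Lambda_v(c)[2]$ is finite.

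Set $\frakH=\HH^1(B_\Qbar,\Z/2)\simeq J_B[2]$. For any field $k\supseteq\Q$, we identify $\frakH^{G_k}$ with the group of classes in $\HH^1(B_k,\Z/2)$ that vanish at $b_0$. By corestriction, such a class $\chi$ has a value $\chi(a)\in\HH^1(k,\Z/2)$ on every $a\in\Pic B_k$. We put
\[
\nu(\chi)=\chi\big(\mathcal O_B(1)\big),\qquad
\frakH_0=\{\chi\in\frakH^{G_\Q}:\nu(\chi)=0\}.
\]
Fix a finite Galois extension $K/\Q$, with group $G$, such that $G_K$ acts trivially on $\frakH$ and $\nu$ vanishes identically over $K$.

If $p$ is an odd prime of good reduction for $B$, then Lang's theorem gives an isomorphism
\begin{equation}\label{eq:Lang}
\frakH^{\Frob_p}\xrightarrow{\ \sim\ }\Hom\big(J_B(\Q_p),\F_2\big),\qquad
\chi\mapsto\big(a\mapsto\chi(a)(\Frob_p)\big).
\end{equation}
By the Weil bounds, when $p$ is large every class in $J_B(\Q_p)/2=J_B(\F_p)/2$ equals $[b-b_0]$ for at least $2^{-2g-1}p$ points $b\in B(\F_p)$. Let $S_0$ be a finite set of places containing $2$ and $\infty$, the primes modulo which $F$ does not define a smooth curve, the primes ramified in $K$, and the primes for which this last assertion fails.

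\subsection{Selmer groups of double covers of the projective line}\label{subsec:Selmer}
Let $\varphi$ be an integral binary form of even degree $n+1\ge6$, with discriminant $\Delta\neq0$, which vanishes at $\infty\in\PP^1$. Let $\Omega$ be the set of its other $n$ roots, and let $J^c$ be the Jacobian of $cz^2=\varphi$. For every $c$ we identify $J^c[2]$ with the module $M\subset\F_2^\Omega$ of vectors of even weight. The Weil pairing is the dot product, and pairing with the point $(r)-(\infty)$ gives the coordinate at $r\in\Omega$.

Let $\langle\ ,\ \rangle_v$ be the Tate pairing on $\HH^1(\Q_v,M)$. For $c\in\Q_v^\times$, let $W_v(c)$ be the image of the Kummer map $\delta\colon J^c(\Q_v)/2\to\HH^1(\Q_v,M)$. It is its own orthogonal complement. A \defi{Selmer structure} is a choice of subspaces $W_v=W_v(c_v)$, with $c_v=1$ for almost all $v$. The $c_v$ need not come from a rational number. Its Selmer group is
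\[
\Sel=\{s\in\HH^1(\Q,M):s_v\in W_v\text{ for all }v\}.
\]
We use the following known facts.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} There are quadratic maps $Q_v\colon\HH^1(\Q_v,M)\to\Q/\Z$, with associated pairings $\langle\ ,\ \rangle_v$, which vanish on $W_v(c)$ for every $c$ and satisfy $\sum_vQ_v(s)=0$ for every global class $s$. See~\cite[\S4]{PR12}, and see~\cite[\S5]{Yu16} or~\cite[\S5]{Mor19} for the independence of $c$.
\item\label{S2} If $p$ is odd, $v_p(\Delta)\le1$ and $c\in\Z_p^\times$, then $W_p(c)$ is the unramified subgroup. Indeed, the N\'eron model has connected special fiber; see~\cite[\S4]{PR12}.
\item\label{S3} Suppose that $p\nmid2\Delta$ and $v_p(c)=1$, and let $\sigma$ be the permutation of $\Omega$ induced by Frobenius. Inertia acts on $J^c[4]$ through $-1$. It follows that $\delta\colon M^\sigma\to W_p(c)$ is an isomorphism, and that $\langle h,\delta(m)\rangle_p=h(\Frob_p)\cdot m$ for every unramified class $h$. In particular, $W_p(c)$ and $W_p(1)\simeq M/(\sigma-1)M$ are complementary and in perfect duality.
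\item\label{S4} If $\Sel=0$, then $\HH^1(\Q,M)\to\bigoplus_v\Hom(W_v,\F_2)$ is bijective, by Poitou--Tate duality.
\item\label{S5} Suppose that $\Sha(J^d)[2^\infty]$ is finite and that the $2$-Selmer group of $J^d$ has dimension one. Then its generator comes from a divisor of degree zero on $dz^2=\varphi$. Indeed, this curve has a rational point, so the Cassels--Tate pairing is alternating~\cite{PS99}, and $\Sha(J^d)[2]$ has even dimension.
\end{enumerate}

Call a permutation $\sigma$ of $\Omega$ \defi{neutral} if it is an $n$-cycle, and \defi{active} if it has cycle type $(1,n-1)$. In the first case $M^\sigma=0$. In the second case $M^\sigma$ is generated by $(r)-(\infty)$, where $r$ is the fixed root, and the coordinate at $r$ identifies $M/(\sigma-1)M$ with $\F_2$.

\begin{lemma}\label{lem:oneprime}
Let $p\nmid2\Delta$, and consider a Selmer structure with $c_p=1$. Let $\Sel'$ be the Selmer group obtained on replacing $c_p$ by an element of valuation one. Put $t=\dim M^\sigma$, and let $\kappa$ be the rank of $\loc_p\colon\Sel\to M/(\sigma-1)M$.
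\begin{enumerate}
\item We have $\dim\Sel'\le\dim\Sel+t-2\kappa$.
\item Suppose that $\Sel=0$ and that $\sigma$ is active, with fixed root $r$. Then $\Sel'$ has dimension one. Its generator $s$ satisfies $s_p=\delta((r)-(\infty))$, and
\[
\sum_{v\ne p}\langle h,s\rangle_v=h(\Frob_p)_r
\]
for every $h\in\HH^1(\Q,M)$ that is unramified at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes in $\Sel'$ that vanish at $p$ form the kernel of $\loc_p$, which has dimension $\dim\Sel-\kappa$. By reciprocity, the image of $\Sel'$ at $p$ is orthogonal to the image of $\Sel$. By~\ref{S3} it therefore has dimension at most $t-\kappa$. This proves (1).

In (2), by~\ref{S4} there is a unique nonzero class $s$ satisfying the local conditions away from $p$, and $s_p\notin W_p(1)$. By~\ref{S1} we have $Q_p(s_p)=0$. The plane $\HH^1(\Q_p,M)$ is spanned by generators of the old and new local conditions, and $Q_p$ takes the value $1/2$ on their sum. So $s_p$ generates the new local condition. The formula follows from reciprocity and~\ref{S3}.
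\end{proof}

\section{Residues and Evaluation}\label{sec:residues}

\begin{prop}\label{prop:local}
Let $p\notin S_0$ and $c\in\Q_p^\times$.
\begin{enumerate}
\item If $v_p(c)=0$, then $\Lambda_p(c)=0$.
\item If $v_p(c)=1$, then restriction to $B$ and~\eqref{eq:Lang} give an injection $\Lambda_p(c)\hookrightarrow\frakH^{\Frob_p}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha\in\Br(X^c_{\Q_p})\{2\}$, normalized so that $\alpha(b_0)=0$, and let $L/\Q_p$ be a finite extension.

Suppose that $v_L(c)$ is even. Then $X^c_L$ has a smooth proper model. Smooth double planes are simply connected, so the geometric special fiber has no nontrivial \'etale double cover. The residue of $\alpha_L$ is therefore constant, and it vanishes because $\alpha(b_0)=0$. Thus $\alpha_L$ extends to the model and vanishes on $X^c(L)$. This proves (1).

If $a$ is a divisor of degree zero on $B$, then $2a$ is the pullback of a cycle of degree zero on $\PP^2$. So $2a=0$ in $A_0(X^c_{\Q_p})$, and the map in (2) is defined. For injectivity, suppose that $\alpha$ vanishes at all closed points of $B_{\Q_p}$. We must show that it vanishes on $X^c(L)$ when $v_L(c)$ is odd.

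Write $X^c_L$ as $\varpi z^2=F$, with $\varpi$ a uniformizer. This equation defines a smooth $\mathcal O_L$-scheme $\mathcal U$ in the total space of $\mathcal O_{\PP^2}(e)$, and $\mathcal U(\mathcal O_L)=X^c(L)$. The special fiber of $\mathcal U$ is a line bundle over the reduction of $B$. The residue of $\alpha_L$ is thus pulled back from that curve. Consequently $\alpha(P)$ depends only on the image of $P\in X^c(L)$ in the reduction of $B$. By Hensel's lemma, some point of $B(L)$ has the same image. Hence $\alpha(P)=0$.
\end{proof}

The next construction is an arithmetic form of the map from $J_B[2]$ to the Brauer group studied in~\cite{CV15}.

\begin{prop}\label{prop:beta}
Let $k$ be $\Q$ or $K$. A class $\chi\in\frakH^{G_k}$ is the residue of some $\beta_\chi\in\Br(\PP^2_k\setminus B)[2]$ if and only if $\nu(\chi)=0$. In that case the pullback of $\beta_\chi$ lies in $\Br X^d_k$ for every $d$. Moreover, there is a class $\beta^0\in\Br B_k$, independent of $d$, such that this pullback restricts to $(\chi,d)+\beta^0$ on $B$.
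\end{prop}

\begin{proof}
Consider the Gysin sequence
\[
\HH^2(\PP^2_k\setminus B,\mu_2)\to\HH^1(B_k,\Z/2)\to\HH^3(\PP^2_k,\mu_2)=\HH^3(k,\mu_2)\oplus\HH^1(k,\Z/2).
\]
Restriction to a rational point off $B$ shows that the first component of the image of $\chi$ is zero. Intersecting with a line shows that the second component is $\nu(\chi)$. This proves the first assertion.

Over the henselization at the generic point of $B$, we may write $\beta_\chi=(\chi,F/x_0^{2e})+\beta'$ with $\beta'$ unramified. On $X^d$ the function $F/x_0^{2e}$ is $d$ times a square. So the pullback is unramified along $B$, and it lies in $\Br X_k^d$ by purity. Its restriction to $B$ is $(\chi,d)+\beta'|_B$. Taking $d=1$ shows that $\beta'|_B\in\Br B_k$.
\end{proof}

We fix the finitely many classes $\beta_\chi$, depending linearly on $\chi$, and enlarge $S_0$ so that each $\beta^0$ extends to the smooth model of $B$ away from $S_0$. Then
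\begin{equation}\label{eq:betaatp}
\text{if $p\notin S_0$ and $v_p(d)=1$, the image of $\beta_\chi$ in $\Lambda_p(d)\subseteq\frakH^{\Frob_p}$ is $\chi$.}
\end{equation}
When $k=K$, this is to be read for primes $p$ that split completely in $K$.

\section{Candidate curves}\label{sec:curves}

\subsection{Rational curves in the plane}
For each $v\in S_0$, each $c\in\Q_v^\times/\Q_v^{\times2}$ and each nonzero $\lambda\in\Lambda_v(c)[2]$, choose a closed point $P\in X^c_{\Q_v}$ with $\lambda(P-\deg(P)b_0)\ne0$. Fix an odd integer $m\ge5$ that exceeds the degree of each of these finitely many points by at least $2$, and put $n=2em-1$.

Let $\calV$ be the lattice of triples $f=(f_0,f_1,f_2)$ of integral binary forms of degree $m$ such that $f(1,0)$ is proportional to $b_0$. Let $\Delta(f)$ be the discriminant of $F\circ f$. If $\Delta(f)\ne0$, then $f$ defines a morphism $\PP^1\to\PP^2$, which lifts to a morphism from the curve $C_f^c\colon cz^2=F\circ f$ to $X^c$. We apply \S\ref{subsec:Selmer} to $\varphi=F\circ f$, and write $\Omega_f$ and $M_f$ for the resulting objects.

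Since $n$ is odd, we have $\F_2^{\Omega_f}=M_f\oplus\F_2$. For $\chi\in\frakH^{G_k}$, let $\gamma_f(\chi)\in\HH^1(k,M_f)$ be the projection of $f^*\chi\in\HH^1(k,\F_2^{\Omega_f})$. The sum of the coordinates of $f^*\chi$ is $\chi(\mathcal O_B(m))=\nu(\chi)$. Hence, for a $k$-rational root $r\in\Omega_f$,
\begin{equation}\label{eq:gamma}
\gamma_f(\chi)_r=\chi(f(r))+\nu(\chi)\quad\text{in }\HH^1(k,\Z/2).
\end{equation}
The map $\gamma_f\colon\frakH\to\HH^1(K,M_f)$ is $G$-equivariant. Its values are unramified outside $S_0$ and the primes dividing $\Delta(f)$.

\begin{lemma}\label{lem:interpolation}\hfill
\begin{enumerate}
\item Let $k$ be a field of characteristic different from $2$ over which $F$ defines a smooth curve. Let $T\subset\A^1_k$ be \'etale of degree at most $m-2$, and prescribe nonzero values for $f$ on $T$. Then $\Delta$ is not identically zero on the resulting affine subspace of $\calV\otimes k$.
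\item The geometric monodromy group of $\Omega_f$, as $f$ varies, is $S_n$.
\item For a set of primes $q$ of positive density, there is a class in $\calV/q^2\calV$ on which $v_q(\Delta)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume that $k$ is algebraically closed. At a point $t\notin T\cup\{\infty\}$ the first jet of $f$ is unconstrained, so a multiple root of $F\circ f$ at $t$ is a condition of codimension at least $2$. At each point of $T\cup\{\infty\}$ the derivative of $f$ is unconstrained, so a multiple root there is a condition of codimension at least $1$. This proves (1).

The variety of triples $(f,t_1,t_2)$, with $t_1\neq t_2$ finite roots of $F\circ f$, is irreducible because the cone over $B$ is irreducible. So the monodromy group is $2$-transitive. Now prescribe a first jet at $t=0$ that is tangent to $B$. The count above gives a point $f^*$ over $\Qbar$ for which $F\circ f^*$ has a root of multiplicity exactly two at $0$ and no other multiple root. The differential of $\Delta$ at $f^*$ is a nonzero multiple of $f\mapsto dF_{f^*(0)}(f(0))$. Thus $\Delta$ has a simple zero at $f^*$, and the local monodromy there is a transposition. This proves (2).

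For (3), take large primes $q$ that split completely in a field of definition of $f^*$. Reduce $f^*$ modulo such a prime, and choose a lift modulo $q^2$ on which $\Delta\ne0$.
\end{proof}

Let $p\notin S_0$ and $a\in J_B(\Q_p)/2$. We say that $f$ \defi{represents $a$ at $p$} if $p\nmid\Delta(f)$ and $[f(r)-b_0]=a$ for some $r\in\Omega_f(\Q_p)$. We say that $f$ \defi{detects} $\lambda\in\Lambda_v(c)$ if the pullback of $\lambda$ to $\Pic^0(C^c_{f,\Q_v})$ is nonzero. Finally, $f$ is \defi{admissible} if $\Delta(f)\ne0$, the Galois group of $\Omega_f$ is $S_n$, and $\gamma_f$ is injective on $\frakH$.

\begin{lemma}\label{lem:proportions}
There is a finite set of places $S\supseteq S_0$ with the following properties.
\begin{enumerate}
\item For $p\notin S$ and $a\in J_B(\Q_p)/2$, the proportion of classes in $\calV/p\calV$ that represent $a$ at $p$ is bounded below by a positive constant.
\item For $v\in S$, $c\in\Q_v^\times$ and $0\ne\lambda\in\Lambda_v(c)[2]$, the $f$ that detect $\lambda$ contain a nonempty open cone in $\calV\otimes\Q_v$.
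\item For each $\epsilon>0$, the inadmissible $f$ lie in a set of residue classes, modulo some integer, of proportion at most $\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $\gg p^3$ pairs $(r,w)$ with $r\in\F_p$ and $w\in\F_p^3$ lying over a point of $B$ in the class $a$. For each pair, the condition $f(r)=w$ has proportion $p^{-3}$. By Lemma~\ref{lem:interpolation}(1), at least half of its solutions have $\Delta(f)\neq0$ once $p$ is large. Each such $f$ arises from at most $n$ pairs. This proves (1) and determines $S$.

In (2), there is a closed point $P$ of degree at most $m-2$ with $\lambda(P-\deg(P)b_0)\neq0$. For $v\in S_0$ this is the choice of $m$. For $v\notin S_0$ we can take $P\in B(\Q_v)$, by Proposition~\ref{prop:local}. Choose a closed point $T\in\A^1_{\Q_v}$ with the same residue field as $P$. By Lemma~\ref{lem:interpolation}(1), some $f$ with $\Delta(f)\ne0$ maps $T$ to the image of $P$ in $\PP^2$. Then $P$ lifts to $C_f^c$ with the same residue field, so $f$ detects $\lambda$. This property is invariant under scaling. It is open by the implicit function theorem and the continuity of evaluation.

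By (1), \eqref{eq:Lang} and \eqref{eq:gamma}, for each nonzero $\chi\in\frakH$ and each large prime $p$ that splits completely in $K$, a fixed positive proportion of classes modulo $p$ forces $\gamma_f(\chi)\ne0$. By Lemma~\ref{lem:interpolation}(2) and the Lang--Weil estimates, each cycle type in $S_n$ occurs as a Frobenius for a fixed positive proportion of classes modulo each large prime. No proper subgroup of $S_n$ meets every conjugacy class, so (3) follows from the Chinese remainder theorem.
\end{proof}

\subsection{Independence}
Suppose that $f^{(1)},\dots,f^{(N)}$ are admissible, and that there are odd primes $q_1,\dots,q_N\notin S$ such that
\begin{equation}\label{eq:private}
v_{q_i}\big(\Delta(f^{(j)})\big)=1\ \text{ if }i=j,\qquad v_{q_i}\big(\Delta(f^{(j)})\big)=0\ \text{ if }i\ne j.
\end{equation}
We abbreviate the objects attached to $f^{(i)}$ by $\Delta_i$, $\Omega_i$, $M_i$, $\gamma_i$ and $C_i^d$.

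\begin{lemma}\label{lem:independence}
Let $E_0/\Q$ be a finite Galois extension unramified at every $q_i$, and let $k\subseteq E_0$. Let $H_i\subset\HH^1(k,M_i)$ be finite subspaces, lifted linearly to spaces of cocycles. Then the homomorphism
\[
G_k\longrightarrow\prod_{i=1}^N\Hom(H_i,M_i)\rtimes S_n
\]
is surjective on $G_{E_0}$.
\end{lemma}

\begin{proof}
Inertia at $q_i$ acts as a transposition on $\Omega_i$ and trivially on the other $\Omega_j$. All of its conjugates lie in $G_{E_0}$, so $G_{E_0}$ surjects onto $S_n^N$. Let $E_1$ be the fixed field of the kernel. Then $\Gal(E_1/k)=S_n^N\times\Gal(E_0/k)$.

Since $n$ is odd, $M_i$ is a nontrivial absolutely simple $S_n$-module. Shapiro's lemma, applied to $\F_2^{\Omega_i}=M_i\oplus\F_2$, gives $\HH^1(S_n,M_i)=0$. Hence $\HH^1(\Gal(E_1/k),M_i)=0$, and $H_i$ injects into $\Hom(G_{E_1},M_i)$.

The image of $G_{E_1}$ is a submodule of $\bigoplus_i\Hom(H_i,M_i)$, and the $M_i$ are pairwise nonisomorphic. A proper submodule would be annihilated by evaluation at a nonzero element of some $H_i$. So the image is everything.
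\end{proof}

\subsection{Choosing the curves}
From now on $x$ is large, and we set
\[
u=\log\log x,\qquad N=\lfloor u^3\rfloor .
\]

\begin{prop}\label{prop:curves}
There is a constant $c_0>0$ such that, for all large $x$, there are admissible $f^{(1)},\dots,f^{(N)}$ and primes $q_i\in[N^2,N^3]$ satisfying~\eqref{eq:private} and the following conditions.
\begin{enumerate}
\item We have $|\Delta_i|\le N^{O(1)}$ for all $i$.
\item For $v\in S$ and $c\in\Q_v^\times$, every nonzero element of $\Lambda_v(c)[2]$ is detected by at least $c_0N$ of the $f^{(i)}$.
\item Call a prime $p\notin S$ \defi{covered} if every element of $J_B(\Q_p)/2$ is represented at $p$ by at least $c_0N$ of the $f^{(i)}$. Then the sum of $1/p$ over the primes $p\le x$ outside $S$ that are not covered is $o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose distinct primes $q_i\in[N^2,N^3]$ and classes modulo $q_i^2$ as in Lemma~\ref{lem:interpolation}(3). Choose the $f^{(i)}$ independently and uniformly among the elements of these classes with coefficients at most $N^{10}$. Then (1) holds.

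Each $f^{(i)}$ is asymptotically equidistributed modulo any fixed integer, modulo any prime $p\le N$, modulo any $q_j$ with $j\ne i$, and among real cones. The probability that some $q_j$ with $j\neq i$ divides $\Delta_i$ is $O(\sum_j1/q_j)=o(1)$. By Lemma~\ref{lem:proportions}(3), the probability that $f^{(i)}$ is inadmissible is also $o(1)$. Condition each $f^{(i)}$ on avoiding these two events.

By Lemma~\ref{lem:proportions}(1) and (2), the probability that $f^{(i)}$ represents a given class at a prime $p\le N$ outside $S$, or detects a given character at a place of $S$, is still bounded below. There are $O(N)$ such requirements. By Hoeffding's inequality, for $c_0$ small enough we can fix the $f^{(i)}$ so that (2) holds and every prime $p\le N$ outside $S$ is covered.

It remains to treat the primes $p>N$. Fix $\tau\in G$ and a linear form $a$ on $\frakH^\tau$. On the coset of $G_K$ above $\tau$, let $\xi_i$ be the indicator function of the following event: the permutation of $\Omega_i$ is active, with fixed root $r$ say, and the cocycle $\gamma_i(\chi)$ has $r$-th coordinate $a(\chi)+\nu(\chi)(\tau)$ for every $\chi\in\frakH^\tau$. Apply Lemma~\ref{lem:independence} with $k=K^\tau$ and $E_0=K$. It shows that the $\xi_i$ are independent, with mean $\pi=((n-1)\#\frakH^\tau)^{-1}$. By~\eqref{eq:gamma}, if $\xi_i(\Frob_p)=1$ and $p\nmid\Delta_i$, then $f^{(i)}$ represents $a$ at $p$.

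Each product $\xi_i\xi_j$ factors through a Galois extension of bounded degree whose ramified primes have product $N^{O(1)}$. Let $Y\ge N$, and consider the primes in $(Y,2Y]$ with Frobenius $\tau$. By~\eqref{eq:GRH}, the averages of $\xi_i$ and $\xi_i\xi_j$ over these primes differ from their expected values by $O(Y^{-1/3})$. This error also absorbs the primes dividing $\Delta_i\Delta_j$. By Chebyshev's inequality, the proportion of these primes at which fewer than $\pi N/2$ of the $f^{(i)}$ represent $a$ is $O(N^{-1}+Y^{-1/3})$.

Decrease $c_0$ so that $c_0\le\pi/2$ for every $\tau$. Summing over $\tau$, $a$ and dyadic intervals, we find that the sum in (3) is $O(u/N+N^{-1/3})=o(1)$.
\end{proof}

\section{Selmer groups of random twists}\label{sec:random}

Fix curves as in Proposition~\ref{prop:curves}, and let $y$ be the least power of $2$ exceeding $\exp(u^5)$. For squarefree $d$, define the group of \defi{relations}
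\[
\calR(d)=\Big\{\lambda\in\bigoplus_v\Lambda_v(d)\ :\ \sum_v\lambda_v(z)=0\text{ for all }z\in A_0(X^d)\Big\}.
\]
It contains the image of $\beta_\chi$ for every $\chi\in\frakH_0$. In this section we show that other relations are very unlikely.

Let $d_0$ be a squarefree integer with $|d_0|\le x$ and at most $\sqrt u+1$ prime factors. Assume that no $q_i$ divides $d_0$, and that all prime factors of $d_0$ outside $S$ are covered. Let $u/3\le l\le2u$, and let $y\le Y_j\le x$ for $1\le j\le l$.

Consider primes $p_j\in(Y_j,2Y_j]$, and put $d=d_0p_1\cdots p_l$. We call $(p_1,\dots,p_l)$ \defi{exceptional} if $d$ is squarefree, $p_l$ splits completely in $K$, and there is a $\lambda\in\calR(d)[2]$ for which one of the following holds, where $\chi=\lambda_{p_l}\in\frakH$.
\begin{enumerate}[label=(\alph*)]
\item $\chi\notin\frakH^G$.
\item $\chi\in\frakH^G$, and $\nu(\chi)(\Frob_p)\ne0$ for some prime $p\notin S$ dividing $d_0$.
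\item $\chi=0$, and $\lambda_v\ne0$ for some place $v$ that lies in $S$ or divides $d_0$.
\end{enumerate}

\begin{prop}\label{prop:random}
There is a constant $c_1>0$ such that, for large $x$, the proportion of exceptional tuples is at most $\exp(-c_1N)$.
\end{prop}

The proof occupies the rest of this section. Choose the $p_j$ independently and uniformly. Tuples for which $d$ is not squarefree are discarded, in the sense that they contribute zero to every probability and expectation below.

\subsection{Fixing the local data}\label{subsec:data}
Let $\Sigma$ consist of $S$ and the primes dividing $d_0\prod_i\Delta_i$, with the $q_i$ removed. Put
\[
E_0=K\big(\sqrt{-1},\sqrt q:q\in\Sigma\text{ finite}\big).
\]
This field is unramified at the $q_i$. We condition on the Frobenius elements $\tau_j\in\Gal(E_0/\Q)$ of the $p_j$, with $\tau_l$ trivial on $K$. The $p_j$ remain independent. By quadratic reciprocity, the square class of $d$ at every place of $\Sigma$ is now fixed.

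Next we make a list of candidates for the remaining local data. A candidate consists of
\begin{itemize}
\item for each $j$, a value for the Legendre symbol of $d/p_j$ modulo $p_j$;
\item for each $j$, an element $\chi_j\in\frakH^{\tau_j}$, standing for $\lambda_{p_j}$;
\item for each $v$ lying in $S$ or dividing $d_0$, an element $\lambda_v\in\Lambda_v(d)[2]$.
\end{itemize}
We require that (a), (b) or (c) holds with $\chi=\chi_l$. There are $\exp(O(u))$ candidates. We do not condition on a candidate being correct. Instead we fix one, bound the probability of an event defined by it, and sum over the candidates at the end.

The chosen Legendre symbol defines a square class $c_{p_j}\in\Q_{p_j}^\times/\Q_{p_j}^{\times2}$ of valuation one. For $0\le j\le l$, let $\Sel_i^j\subset\HH^1(\Q,M_i)$ be the Selmer group defined by the class of $d$ at the places of $\Sigma$, by $c_{p_1},\dots,c_{p_j}$ at $p_1,\dots,p_j$, and by the class of $1$ elsewhere. It depends only on $p_1,\dots,p_j$. If the Legendre symbols are correct, then~\ref{S2} shows that $\Sel_i^l$ is the $2$-Selmer group of the Jacobian of $C_i^d$.

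The group $\Sel_i^0$ embeds in $L_i^\times/L_i^{\times2}$, where $L_i$ is the field of degree $n$ defined by $\Omega_i$. Its elements have even valuation outside $S$ and the primes dividing $d_0\Delta_i$. The class number of $L_i$ is $N^{O(1)}$ by Minkowski's bound. Therefore
\begin{equation}\label{eq:initial}
\dim\Sel_i^0=O(\sqrt u+\log N)=O(\sqrt u).
\end{equation}
By Lemma~\ref{lem:oneprime}(1), we also have $\dim\Sel_i^j=O(u)$ for every $j$.

\subsection{The distribution of one step}\label{subsec:step}
Fix $p_1,\dots,p_{j-1}$. Let $k$ be $\Q$ or $K$, and let $H_i\subset\HH^1(k,M_i)$ be subspaces of dimension $O(u)$ that are unramified outside $\Sigma$, the $q_i$, and $p_1,\dots,p_{j-1}$. The Galois extension of $\Q$ generated by $E_0$, the $\Omega_i$ and the $H_i$ has degree $\exp(O(u^4))$. The logarithm of the product of its ramified primes is $O(\log x)$. As $Y_j\ge\exp(u^5)$, the relative error in~\eqref{eq:GRH} is $O(y^{-1/3})$.

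By Lemma~\ref{lem:independence}, the distribution of $\Frob_{p_j}$ is therefore at most $1+u^{-2}$ times the following distribution: \emph{independently for each $i$, the permutation $\sigma_i$ of $\Omega_i$ is uniform in $S_n$, and, given $\sigma_i$, the localization $H_i\to M_i/(\sigma_i-1)M_i$ is a uniform linear map.} The product of the factors $1+u^{-2}$ over all $l$ steps is less than $2$.

\begin{lemma}\label{lem:drift}
There is a constant integer $R\ge1$ with the following property. Let $I\subseteq\{1,\dots,N\}$ be fixed, and let $u/4\le j\le l$. With probability at most $2^{1-\#I}$, we have $\dim\Sel_i^j>R$ for at least half of the $i\in I$.
\end{lemma}

\begin{proof}
Consider a space of dimension $\rho$, and let $t$ and $\kappa$ be as in Lemma~\ref{lem:oneprime}, distributed as above. As $\rho\to\infty$, the probability that $\kappa=t$ tends to $1$. Moreover $\EE(2^{-t})<1$, since active permutations have $t=1$. So there are constants $\theta<1$ and $A$ such that
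\[
\EE\big(2^{\rho+t-2\kappa}\big)\le\theta\,2^\rho+A\qquad\text{for all }\rho\ge0.
\]
Put $Z_i^j=\#\Sel_i^j$. By Lemma~\ref{lem:oneprime}(1) and \S\ref{subsec:step}, for any $a,b\ge0$ we have
\[
\EE\Big(\prod_{i\in I}(a+bZ_i^j)\ \Big|\ p_1,\dots,p_{j-1}\Big)\le(1+u^{-2})\prod_{i\in I}\big(a+bA+b\theta Z_i^{j-1}\big).
\]
Iterating, and using~\eqref{eq:initial} and $j\ge u/4$, we obtain
\[
\EE\Big(\prod_{i\in I}Z_i^j\Big)\le2\prod_{i\in I}\Big(\frac A{1-\theta}+\theta^jZ_i^0\Big)\le2A_1^{\#I},\qquad A_1=\frac A{1-\theta}+1.
\]
Choose $R$ with $2^{R/2}\ge2A_1$, and apply Markov's inequality.
\end{proof}

\subsection{Testing a relation on one curve}
The candidate defines a linear form $\ell_{i,v}$ on each local condition $W_{i,v}$ of $\Sel_i^{l-1}$, as follows. If $v$ lies in $S$ or divides $d_0$, we take the pullback of $\lambda_v$ to $C_i^d$. If $v=p_j$ with $j<l$, then $W_{i,v}=M_i^{\sigma_i}$ by~\ref{S3}. Its elements are the Galois stable subsets $T\subset\Omega_i$ of even size, and we set
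\[
\ell_{i,v}(T)=\chi_j\Big(\sum_{r\in T}\big(f^{(i)}(r)-b_0\big)\Big)(\Frob_{p_j}).
\]
At all other places we set $\ell_{i,v}=0$. If the candidate is correct for $d$ and $\lambda$, then $\ell_{i,v}$ is the pullback of $\lambda_v$ for every $v\neq p_l$, by Proposition~\ref{prop:local}.

Suppose that $\Sel_i^{l-1}=0$. By~\ref{S4}, there is a unique $h_i\in\HH^1(\Q,M_i)$ with $\langle h_i,\cdot\rangle_v=\ell_{i,v}$ on $W_{i,v}$ for all $v$. It depends only on $p_1,\dots,p_{l-1}$, and it is unramified outside $\Sigma$, the $q_i$ and these primes. Put
\[
\eta_i=h_i+\gamma_i(\chi)\in\HH^1(K,M_i).
\]

\begin{lemma}\label{lem:nonzero}
There is a set $I$ of at least $c_0N$ indices, depending on the candidate but not on the $p_j$, such that $\eta_i\ne0$ whenever $i\in I$ and $\Sel_i^{l-1}=0$.
\end{lemma}

\begin{proof}
In case (a), take all indices. The class $h_i$ is $G$-invariant. The class $\gamma_i(\chi)$ is not, because $\gamma_i$ is injective and equivariant.

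In cases (b) and (c), the class $\gamma_i(\chi)$ is defined over $\Q$. Restriction to $K$ is injective, since $M_i^{G_K}=0$. So it is enough to show that $h_i$ and $\gamma_i(\chi)$ pair differently with some $W_{i,v}$.

In case (b), let $I$ consist of the indices for which $f^{(i)}$ represents $0$ at the given prime $p$, by a root $r$ say. Then $\ell_{i,p}$ vanishes on $\delta((r)-(\infty))$. By~\ref{S3} and~\eqref{eq:gamma}, the pairing of $\gamma_i(\chi)$ with this class is $\nu(\chi)(\Frob_p)\neq0$.

In case (c) we have $\gamma_i(\chi)=0$, and we let $I$ consist of the indices for which $f^{(i)}$ detects $\lambda_v$. If $v\in S$, there are at least $c_0N$ of them by Proposition~\ref{prop:curves}(2). If $v\notin S$, then $\lambda_v$ is nonzero on some $a\in J_B(\Q_v)/2$ by Proposition~\ref{prop:local}. Every $f^{(i)}$ representing $a$ then detects $\lambda_v$, and $v$ is covered.
\end{proof}

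Say that an index $i$ \defi{succeeds} if $\Sel_i^{l-1}=0$, the permutation of $\Omega_i$ induced by $\Frob_{p_l}$ is active, and $\eta_i(\Frob_{p_l})_r=1$, where $r$ is the fixed root.

\begin{lemma}\label{lem:succeeds}
Suppose that the candidate is correct for $d$ and for an element $\lambda\in\bigoplus_v\Lambda_v(d)[2]$. If some index succeeds, then $\lambda\notin\calR(d)$.
\end{lemma}

\begin{proof}
Suppose that $i$ succeeds. By Lemma~\ref{lem:oneprime}(2), the $2$-Selmer group of the Jacobian of $C_i^d$ has dimension one. By~\ref{S5}, its generator $s$ comes from a divisor on $C_i^d$. Let $z\in A_0(X^d)$ be the image of this divisor. Since $2\lambda=0$, the value $\lambda_v(z)$ depends only on $s_v$. Lemma~\ref{lem:oneprime}(2) gives
\[
\sum_{v\ne p_l}\lambda_v(z)=\sum_{v\neq p_l}\langle h_i,s\rangle_v=h_i(\Frob_{p_l})_r.
\]
At $p_l$ we have $s_{p_l}=\delta((r)-(\infty))$. Since $p_l$ splits completely in $K$, equation~\eqref{eq:gamma} gives
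\[
\lambda_{p_l}(z)=\chi\big(f^{(i)}(r)-b_0\big)(\Frob_{p_l})=\gamma_i(\chi)(\Frob_{p_l})_r.
\]
Hence $\sum_v\lambda_v(z)=\eta_i(\Frob_{p_l})_r\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
Fix a candidate, and let $I$ be as in Lemma~\ref{lem:nonzero}. Apply Lemma~\ref{lem:drift} with $j=l-R-1$. Outside an event of probability $2^{1-\#I}$, at least half of the $i\in I$ satisfy $\dim\Sel_i^{l-R-1}\le R$. We impose a requirement on each of these indices at each of the remaining $R+1$ steps.

At the steps $l-R,\dots,l-1$, if the current Selmer group is zero we require $\sigma_i$ to be neutral. If it is nonzero, we require $\sigma_i$ to be active and the localization map to be nonzero. By Lemma~\ref{lem:oneprime}(1), an index meeting these requirements has $\Sel_i^{l-1}=0$. At step $l$ we require that the index succeeds.

In the distribution of \S\ref{subsec:step}, each requirement is met with probability at least $\varepsilon=1/(2n)$, independently for different indices. At the last step this uses $k=K$, $H_i=\langle\eta_i\rangle$ and Lemma~\ref{lem:nonzero}. Suppose that $U$ indices have met all requirements so far, and that $w$ steps remain. By induction on $w$, the probability that none of them meets all the remaining requirements is at most $(1+u^{-2})^w(1-\varepsilon^w)^U$. Thus the probability that no index succeeds is at most
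\[
2^{1-c_0N}+2\big(1-\varepsilon^{R+1}\big)^{c_0N/2}.
\]

If the tuple is exceptional, then by Lemma~\ref{lem:succeeds} there is a candidate for which no index succeeds. There are $\exp(O(u))$ candidates and $N=\lfloor u^3\rfloor$, so the proposition follows.
\end{proof}

\section{The group of relations}\label{sec:main}

\begin{thm}\label{thm:relations}
Under the hypotheses of Theorem~I, the map $\chi\mapsto\beta_\chi$ is an isomorphism $\frakH_0\xrightarrow{\sim}\calR(d)$ for all but $o(x)$ squarefree integers $d$ with $|d|\le x$.
\end{thm}

\begin{proof}
All but $o(x)$ of these integers have the following properties.
\begin{enumerate}
\item No $q_i$ divides $d$, and every prime factor of $d$ outside $S$ is covered.
\item The integer $d$ has at most $\sqrt u$ prime factors below $y$, and between $u/2$ and $2u$ prime factors above $y$.
\item Every conjugacy class of $G$ is the Frobenius class of a prime factor of $d$ above $y$.
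\end{enumerate}
Indeed, (1) follows from Proposition~\ref{prop:curves}(3) and $\sum_i1/q_i\le1/N$. Since $\log\log y=O(\log u)$, properties (2) and (3) follow from the Tur\'an--Kubilius inequality and the Chebotarev theorem.

Let $d$ have these properties, and choose a prime factor $p^*>y$ of $d$ that splits completely in $K$. By~\eqref{eq:betaatp} at $p^*$, the map $\frakH_0\to\calR(d)$ is injective.

Suppose that its image is all of $\calR(d)[2]$. If $\lambda\in\calR(d)$ had order $4$, then $2\lambda=\beta_\chi$ for some $\chi\neq0$. But $2\lambda$ vanishes at $p^*$, because $\Lambda_{p^*}(d)$ is killed by $2$. This contradicts~\eqref{eq:betaatp}. So in this case the map is an isomorphism.

It remains to count the $d$ for which some $\lambda\in\calR(d)[2]$ is not in the image. Put $\chi=\lambda_{p^*}$. If $\chi\in\frakH_0$, we subtract $\beta_\chi$ from $\lambda$. There are then three possibilities.
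\begin{itemize}
\item We have $\chi\notin\frakH^G$.
\item We have $\chi\in\frakH^G$ and $\nu(\chi)\ne0$. The character $\nu(\chi)$ factors through $G$, so by (3) it is nontrivial at some prime $v>y$ dividing $d$. Necessarily $v\ne p^*$.
\item We have $\chi=0$, and $\lambda_v\ne0$ at some place $v\neq p^*$. By Proposition~\ref{prop:local}(1), this place lies in $S$ or divides $d$.
\end{itemize}
Let $d_0$ be the product of the sign of $d$, its prime factors below $y$, and the place $v$ if there is one and it is a prime above $y$. Write $d=d_0p_1\cdots p_l$ with $p_l=p^*$, and let the $Y_j$ be the powers of $2$ with $p_j\in(Y_j,2Y_j]$. Then $(p_1,\dots,p_l)$ is exceptional in the sense of \S\ref{sec:random}.

Every tuple in the same box satisfies $|d_0|p_1\cdots p_l\le2^lx$. By Proposition~\ref{prop:random}, the number of integers $d$ under consideration is therefore at most
\[
\exp(-c_1N)\sum_{l\le2u}2^{l+1}x\Big(\sum_{p\le2x}\frac1p\Big)^l=x\exp\big(-c_1N+O(u\log u)\big)=o(x).\qedhere
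\]
\end{proof}

\begin{proof}[Proof of Theorem I]
Let $d$ satisfy the conclusion of Theorem~\ref{thm:relations}. Subtracting a multiple of $b_0$, we may assume that the $z_v$ have degree zero. Let $\Lambda\subseteq\bigoplus_v\Lambda_v(d)$ be the image of $\bigoplus_v\Br X^d_{\Q_v}[2^k]$. By Proposition~\ref{prop:local}(1), this is a finite group.

The family $(z_v)$ defines a character of $\Lambda$, and by hypothesis this character is trivial on $\Lambda\cap\calR(d)$. That subgroup is the annihilator of $A_0(X^d)$ in $\Lambda$. By duality for finite abelian groups, the character is defined by some $z\in A_0(X^d)$. This is the first assertion.

For finite $v$, the groups $\HH^4(X^d_{\Q_v},\mu_{2^k}^{\otimes2})$ and $\HH^2(X^d_{\Q_v},\mu_{2^k})$ are in perfect duality. The pairing of the latter with the class of a zero-cycle factors through $\Br X^d_{\Q_v}[2^k]$. This gives the second assertion.
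\end{proof}

\begin{cor}\label{cor:rank}
Under the hypotheses of Theorem~I, for squarefree $d$ outside a set of density zero we have
\[
\dim_{\F_2}A_0(X^d)/2\ \ge\ \Big(\frac{2g}{[K:\Q]}-o(1)\Big)\log\log|d|.
\]
\end{cor}

\begin{proof}
Let $w(d)$ be the number of primes $p\notin S_0$ that divide $d$ and split completely in $K$. At each of them $\Lambda_p(d)=\frakH$, by~\eqref{eq:betaatp} with $k=K$. By Theorem~\ref{thm:relations}, for almost all $d$ the kernel of
\[
\frakH^{\oplus w(d)}\longrightarrow\Hom\big(A_0(X^d),\F_2\big)
\]
has dimension at most $2g$. The normal order of $w(d)$ is $[K:\Q]^{-1}\log\log|d|$.
\end{proof}

\section{K3 surfaces with a transcendental obstruction}\label{sec:example}

Let $\mathbf M$ be a symmetric $3\times3$ matrix of integral ternary quadratic forms such that $F=\det\mathbf M$ defines a smooth sextic with a rational point. The surfaces $X^d$ are then K3 surfaces of the kind studied by Hassett and V\'arilly-Alvarado~\cite{HVA13}.

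The conic bundle with Gram matrix $\mathbf M$ defines a class in $\Br(\PP^2\setminus B)[2]$. Geometrically, its residue is the \'etale double cover given by the $2$-torsion line bundle
\[
\operatorname{coker}\big(\mathbf M\colon\mathcal O(-4)^3\to\mathcal O(-2)^3\big)
\]
on $B$. This line bundle has no nonzero sections, so the cover is geometrically connected. Subtract a constant from the residue so that it vanishes at $b_0$. This does not change its value on $\mathcal O_B(1)$, which has even degree. By the Gysin sequence in the proof of Proposition~\ref{prop:beta}, we obtain a nonzero element $\chi\in\frakH_0$.

Suppose in addition that the geometric Picard number is one, a condition that does not depend on $d$. Then $\HH^1(\Q,\Pic X^d_\Qbar)=0$, so every algebraic Brauer class on $X^d$ is constant. By~\eqref{eq:betaatp}, the class $\beta_\chi$ is nonzero on $A_0(X^d_{\Q_p})$ for every $p\notin S_0$ dividing $d$. Thus, for all but finitely many squarefree $d$, it is transcendental and obstructs weak approximation for zero-cycles on $X^d$. Under the hypotheses of Theorem~I, for almost all $d$ the classes attached to $\frakH_0$ account for the whole $2$-primary obstruction.

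\end{document}
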